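\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{thmi}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
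\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{Conservativity of Scholze's functor on all smooth\\
mod $p$ representations of $\mathrm{GL}_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a finite extension of $\mathbb{Q}_p$ with $p$ odd.
We show that Scholze's mod $p$ Jacquet--Langlands functor,
taken over sufficiently large algebraically closed fields,
is conservative on the bounded below derived category of
all smooth representations of $\mathrm{GL}_2(F)$.
No admissibility, finite generation or genericity is assumed.
The proof is local.
Using a composition of two modifications of vector bundles on the
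Fargues--Fontaine curve, we show that a complex killed by the functor
has parabolically induced cohomology.
Then we show by Artin--Schreier theory that
no nonzero parabolic induction is killed.
It follows that the functor detects isomorphisms and
the supports of flat families of representations.
\end{abstract}

\section*{Introduction}

Let $F$ be a finite extension of $\bQ_p$.
In \cite{Sch18}, Scholze attaches to a smooth mod $p$ representation
$\pi$ of $\GL_n(F)$ an \'etale sheaf $\cF_{\pi}$ on $\bP^{n-1}$,
by descent along the Gross--Hopkins period morphism.
For a complete algebraically closed extension $C$ of $F$, the complex
\[
 \cJ_C(\pi)=R\Gamma(\bP^{n-1}_C,\cF_{\pi})
\]
has an action of the multiplicative group of
the division algebra of invariant $1/n$ over $F$.
It is a candidate for a mod $p$ Jacquet--Langlands correspondence.
A basic problem is whether $\cJ_C(\pi)$ can vanish for a nonzero $\pi$.
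With $\ell$-adic coefficients for $\ell \neq p$,
the irreducible principal series are killed.

For $\GL_2(\bQ_p)$, Pa\v{s}k\={u}nas \cite{Pas22} proved
non-vanishing results by global methods,
using a vanishing theorem of Ludwig \cite{Lud17}.
See \cite{DPS23} and \cite{HW24} for further results on this group.
Hansen--Mann \cite{HM22} proved a duality theorem.
Combining it with \cite{Pas22}, they showed that generic
principal series of $\GL_2(\bQ_p)$ are not killed if $p>3$,
and they conjectured the same for every $F$.

These results concern admissible representations.
Many natural smooth representations, such as compact inductions,
are not admissible.
If $F \neq \bQ_p$, even an irreducible smooth representation
need not be admissible (\cite{Le19}).
For such representations there is no Gelfand--Kirillov dimension,
and the finiteness theorem of \cite{Sch18} and the duality theorem
for $\cJ_C$ in \cite{HM22} do not apply.
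Further, $\cJ_C(\pi)$ can grow with $C$.

In this paper, we solve the problem for $n=2$ and odd $p$,
for all smooth representations and bounded below complexes of them.
We put $G=\GL_2(F)$.
Let $D^+(G)$ be the bounded below derived category of
smooth representations of $G$ over $\bF_p$.

\begin{thmi}[Theorem \ref{thm:main}]\label{thmi:main}
Assume that $p$ is odd.
Let $A$ be a nonzero object of $D^+(G)$.
Then there is a complete algebraically closed extension $C_0$ of $F$
such that $\cJ_C(A) \neq 0$ for every
complete algebraically closed extension $C$ of $C_0$.
\end{thmi}

The theorem applies to representations over any ring of
characteristic $p$ by restriction of scalars.
It has the following consequences:

\begin{thmi}[Corollaries \ref{cor:iso}, \ref{cor:family} and \ref{cor:fixed}]
\label{thmi:cor}
Assume that $p$ is odd.
\begin{enumerate}
\item
A morphism $f$ in $D^+(G)$ is an isomorphism if
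$\cJ_C(f)$ is an isomorphism for every $C$.
\item
Let $\pi$ be a smooth representation of $G$ on a flat module over
a commutative $\bF_p$-algebra $\Lambda$, and let $k$ be the residue field
of a prime ideal of $\Lambda$.
Then $\pi \otimes_{\Lambda} k \neq 0$ if and only if
$\cJ_C(\pi) \otimes^{\bL}_{\Lambda} k \neq 0$ for some $C$.
\item
For every $C$, the variant of $\cJ_C$ with almost $\cO^+/p$-coefficients
defined in \cite{HM22} kills no nonzero object of $D^+(G)$,
and $\cJ_C$ itself kills no nonzero admissible representation
over a finite field.
\end{enumerate}
\end{thmi}

The proof of Theorem \ref{thmi:main} has two parts.
In the first part, we consider the moduli space of
successive modifications $\cO^2 \subset \sE' \supset \sE''$
on the Fargues--Fontaine curve.
For $\ell$-adic coefficients, the cohomology of such a convolution space
is decomposed according to the middle bundle in \cite[\S 5]{Ima19}.
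We use the same decomposition, together with the unit and the counit of
a Hecke operator and its dual as in \cite[IX.2]{FS21}.
We construct these two morphisms directly with $\bF_p$-coefficients.
Their composite is multiplication by $-2$.
If $A$ is killed by every $\cJ_C$, the part where $\sE'$ is stable
contributes nothing, and the composite factors through
a representation induced from a Borel subgroup $B$.

This is not yet a parabolic induction, because
the unipotent radical $N$ of $B$ acts nontrivially on the
inducing representation.
The main point is that the action of $N$ extends to
a connected Banach--Colmez space, while the counit takes values in
a discrete space.
Hence the counit factors through the $N$-coinvariants.
We deduce that each $H^m(A)$ is a parabolic induction
(Proposition \ref{prop:induced}).

The second part is the following result, which holds also for $p=2$.

\begin{thmi}[Proposition \ref{prop:ind} and Corollary \ref{cor:HM}]
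\label{thmi:ind}
Let $\sigma$ be a nonzero smooth representation of the diagonal torus of $G$
over $\bF_p$.
Then $\cJ_C(\Ind_B^G \sigma) \neq 0$ for every $C$.
\end{thmi}

This contains the conjecture of Hansen--Mann mentioned above.
Its proof uses the quotient of the Lubin--Tate tower by $B$,
which was introduced in \cite{Lud17} and is also used in \cite{HM22}.

We do not settle the problem for $p=2$ or for $n \geq 3$.
For $p=2$, the composite above is zero.
For $n \geq 3$, the complement of Drinfeld's space is not a profinite set,
and our argument with the $N$-coinvariants does not apply as it stands.

Section \ref{sec:sheaves} recalls facts on sheaves attached to
smooth representations.
In \S \ref{sec:moduli}, we introduce the convolution space and
a cycle class on it.
The first part of the proof is given in \S \ref{sec:retr},
and the second part in \S \ref{sec:ind}.
We put them together in \S \ref{sec:cons}.

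\subsection*{Notation}
Let $\cO_F$ be the ring of integers of $F$,
with a uniformizer $\varpi$ and residue field $\bF_q$.
The letters $C$, $C'$ and $C_0$ denote complete algebraically closed
non-archimedean extensions of the completed maximal unramified extension of $F$.
Over such a field, we fix an isomorphism $\mu_p \simeq \bF_p$.
We identify a rigid analytic space with its diamond.
Cohomology means \'etale cohomology unless otherwise stated.

Let $B=TN$ be the upper triangular Borel subgroup of $G$,
where $T$ is the diagonal torus.
Let $\ol{N}$ be the opposite of $N$.
We put $n(u)=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$.
All representations are smooth and over $\bF_p$ unless otherwise stated,
and inductions are not normalized.
For a representation $V$ of $B$, let $V(N)$ be the span of the vectors
$n(u)v-v$, and put $V_N=V/V(N)$.

\section{Sheaves attached to smooth representations}\label{sec:sheaves}

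We use the following facts from \cite[\S 14]{Sch17},
which hold for arbitrary abelian sheaves.
The \'etale cohomology of a locally spatial diamond agrees with
the v-cohomology.
The cohomology of a spatial diamond commutes with filtered colimits of sheaves,
and takes cofiltered limits of spatial diamonds to colimits.
In particular, let $f \colon X' \to X$ be a quasi-compact quasi-separated
morphism of locally spatial diamonds, and let
$y \colon \Spa(K,K^+) \to X$ be a quasi-pro-\'etale geometric point.
Then we have
\begin{equation}\label{eq:stalk}
 (Rf_* \cG)_y \simeq R\Gamma(X' \times_X \Spa(K,K^+),\cG)
\end{equation}
for a bounded below complex $\cG$ of \'etale sheaves on $X'$.
We use no other base change theorem for $\bF_p$-sheaves.

Let $H$ be a locally profinite group, and let $\wt{X} \to X$ be a
pro-\'etale $H$-torsor over a locally spatial diamond.
For a representation $V$ of $H$, let $\cF_V$ be the \'etale sheaf on $X$
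whose sections over $U$ are the continuous $H$-equivariant maps
$\lvert \wt{X} \times_X U \rvert \to V$, as in \cite[\S 3]{Sch18}.
The functor $V \mapsto \cF_V$ is exact, and commutes with
direct sums and pullbacks.
A trivialization of the torsor identifies $\cF_V$ with the constant sheaf $V$.
For a bounded below complex $A$ of representations,
we define $\cF_A$ termwise.

\begin{lem}\label{lem:rank}
Assume that $X$ is a spatial diamond over $\Spa(K,K^+)$,
where $K$ is an algebraically closed perfectoid field and
$K^+$ is an open bounded valuation subring.
Let $X'$ be its base change to $\Spa(K,\cO_K)$.
Then $R\Gamma(X,\cF_A) \simeq R\Gamma(X',\cF_A)$.
\end{lem}
\begin{proof}
The fiber of $f \colon X' \to X$ over a geometric point
$\Spa(L,L^+)$ is of the form $\Spa(L,L'^+)$ for
a valuation ring $L'^+ \supset L^+$.
The torsor is trivial over $\Spa(L,L^+)$.
Hence $\cF_A \to Rf_* f^* \cF_A$ is an isomorphism by \eqref{eq:stalk}.
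\end{proof}

Let $h \in H^2(\bP^1_C,\bF_p)$ be the first Chern class of $\cO(1)$.

\begin{lem}\label{lem:P1}
Let $S$ be a spatial diamond over $\Spd C$, and let
$\pr \colon \bP^1_C \times_{\Spd C} S \to S$ be the projection.
For a bounded below complex $A$ of $\bF_p$-vector spaces,
the classes $1$ and $h$ give an isomorphism
$A \oplus A[-2] \simeq R\pr_* A$.
\end{lem}
\begin{proof}
We may assume that $A=\bF_p$.
By \eqref{eq:stalk} and Lemma \ref{lem:rank},
we may assume that $S=\Spd C'$.
Since $C'$ has characteristic $0$, the claim follows from
the comparison with the algebraic projective line
(\cite[Theorem 3.7.2]{Hub96}).
\end{proof}

\section{Moduli of modifications}\label{sec:moduli}

\subsection{Lubin--Tate tower}

For a perfectoid space $S$ over $\Spd C=\Spa C^{\flat}$,
let $X_S$ be the relative Fargues--Fontaine curve for $F$.
The untilt $S^{\sharp}$ over $C$ defines a Cartier divisor
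$\infty$ of $X_S$.
We have $\cO(\infty) \simeq \cO(1)$ by \cite[Proposition II.2.3]{FS21}.
Let $\sE=\cO(1/2)$ be the stable bundle of rank $2$ and degree $1$.

We view $\bP^1_C$ as the moduli space of
invertible quotients $\cL$ of $\sE|_{\infty}$.
The kernel of $\sE \to \cL$ is trivial at every geometric point.
Its trivializations form a pro-\'etale $G$-torsor
\[
 \cM \lra \bP^1_C .
\]
So $\cM$ is the moduli space of injections $\cO^2 \to \sE$
whose cokernel is an invertible sheaf on $\infty$.
This is the Lubin--Tate tower at infinite level
with its period morphism (\cite[\S 6]{SW13}, \cite[Lectures 23 and 24]{SW20}).
For $A \in D^+(G)$, we put
\[
 \cJ_C(A)=R\Gamma(\bP^1_C,\cF_A), \qquad
 \cJ^i_C(A)=H^i(\bP^1_C,\cF_A).
\]
Another convention for the action on $\cM$ changes this functor by an
automorphism of $G$, which does not affect our results.

\begin{lem}\label{lem:basic}
\begin{enumerate}
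\item\label{en:inj}
For $A \in D^+(G)$ and $C \subset C'$, the map
$\cJ^i_C(A) \to \cJ^i_{C'}(A)$ is injective.
\item\label{en:H0}
For a representation $V$ of $G$, the space $\cJ^0_C(V)$ embeds in $V$.
\end{enumerate}
\end{lem}
\begin{proof}
A finite subset $\Sigma$ of $\cO_{C'}$ defines a $C'$-point of
the closed unit polydisc over $C$ with coordinates indexed by $\Sigma$.
The diamond $\Spd C'$ is the cofiltered limit,
over all $\Sigma$, of the rational neighborhoods $U$ of these points.
Each $U$ has a $C$-point, so that
$H^i(\bP^1_C,\cF_A) \to H^i(\bP^1_C \times U,\cF_A)$ is injective.
We obtain the claim \ref{en:inj} by taking the colimit.

The zero locus of a continuous equivariant map $\lvert \cM \rvert \to V$
is the inverse image of an open and closed subset of $\bP^1_C$.
Hence evaluation at a point of $\cM$ is injective on $\cJ^0_C(V)$.
This shows the claim \ref{en:H0}.
\end{proof}

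\begin{defn}
We say that $A \in D^+(G)$ is $\cJ$-null if $\cJ_C(A)=0$ for every $C$.
\end{defn}

\subsection{Convolution space}

We fix $C$ and a bounded below complex $A$ of representations of $G$.

Let $P$ be the moduli space of vector bundles $\sE'$ with
$\cO^2 \subset \sE' \subset \cO(\infty)^2$
such that $\sE'/\cO^2$ is an invertible sheaf on $\infty$.
Such a bundle corresponds to a line $L \subset \cO_{S^{\sharp}}^2$
by $\sE'/\cO^2=L \otimes \cO(\infty)|_{\infty}$.
So $P$ is another projective line over $C$.
Let $\partial \subset P$ be the closed profinite subspace $\bP^1(F)$.
At a geometric point of $P$, we have
\begin{equation}\label{eq:types}
 \sE' \simeq
 \begin{cases}
 \cO(1) \oplus \cO & \textrm{if $L \in \bP^1(F)$,}\\
 \cO(1/2) & \textrm{otherwise}
 \end{cases}
\end{equation}
(see \cite[Chapitre 8]{FF18} and \cite[\S 7]{SW13}).

Let $Z$ be the moduli space of pairs $(\sE',\cL)$, where
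$\sE'$ is a point of $P$ and $\cL$ is an invertible quotient of
$\sE'|_{\infty}$.
We write $\sE''$ for the kernel of $\sE' \to \cL$,
so that $Z$ classifies chains
\[
 \cO^2 \subset \sE' \supset \sE'' .
\]
This is the convolution of two minuscule Schubert varieties,
and is a spatial diamond by \cite[Proposition 20.4.5]{SW20}.
Let $\rho \colon Z \to P$ be the projection.
It has a section $e \colon P \to Z$ given by $\sE''=\cO^2$,
which is a closed immersion.
We put $Z_{\partial}=\rho^{-1}(\partial)$.

The locus $Z^{\circ} \subset Z$ where $\sE''$ is trivial at geometric points
is open, and the isomorphisms $\cO^2 \simeq \sE''$ form a
pro-\'etale $G$-torsor over $Z^{\circ}$ by \cite[Theorem III.2.4]{FS21}.
Let $\cA$ be the extension by zero to $Z$ of the complex $\cF_A$
defined by this torsor.

The group $G$ acts on $P$ and $Z$ through its action on $\cO(\infty)^2$.
An element $g$ carries $\sE''$ isomorphically onto $g\sE''$.
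Hence the action lifts to the torsor and to $\cA$.
The torsor has a tautological trivialization along $e$.
It identifies $e^*\cA$ with the constant complex $A$,
on which $G$ acts in the given way.

\begin{lem}\label{lem:support}
Assume that $A$ is $\cJ$-null.
Let $S$ be an affinoid perfectoid space over $\Spd C$.
Then the restriction
\[
 R\Gamma(Z \times_{\Spd C} S,\cA) \lra
 R\Gamma(Z_{\partial} \times_{\Spd C} S,\cA)
\]
is an isomorphism.
\end{lem}
\begin{proof}
We indicate the base change to $S$ by a subscript.
Let $\Spa(K,K^+)$ be a geometric point of $P_S$ outside $\partial_S$,
and let $C'$ be the untilt of $K$ over $C$.
We can choose an isomorphism $\sE' \simeq \sE$ over this point
by \eqref{eq:types}.
It identifies the fiber of $\rho_S$ with the base change of
$\bP^1_C$ to $\Spa(K,K^+)$, and the restriction of $\cA$ with $\cF_A$.
By \eqref{eq:stalk} and Lemma \ref{lem:rank},
the stalk of $R\rho_{S,*}\cA$ at this point is $\cJ_{C'}(A)=0$.
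Hence $R\rho_{S,*}\cA$ is supported on $\partial_S$.
Since $\partial_S$ is closed and stable under generalization,
\eqref{eq:stalk} also shows that the restriction of $R\rho_{S,*}\cA$
to $\partial_S$ is the direct image of $\cA|_{Z_{\partial,S}}$.
The claim follows.
\end{proof}

\begin{lem}\label{lem:class}
There is a $G$-invariant morphism $c \colon e_*\bF_p \to \bF_p[2]$
in the derived category of \'etale sheaves on $Z$
such that $e^*c=-2h$ in $H^2(P,\bF_p)$.
\end{lem}
\begin{proof}
Let $\cK$ be the image of $\cO^2$ in $\sE'|_{\infty}$.
It is a line subbundle isomorphic to $\cO_{S^{\sharp}}^2/L$.
The composite $\cK \to \sE'|_{\infty} \to \cL$ is a section $\theta$ of
the line bundle $\cN=\cK^{-1} \otimes \cL$ on the v-site of $Z$.
At a geometric point, $\theta$ vanishes if and only if
$\cO^2 \subset \sE''$, that is, $\cO^2=\sE''$.
So $\theta$ trivializes $\cN$ over $Z \setminus e(P)$.

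The Kummer sequence for $p$ and the units of the untilted structure sheaf
is exact on the v-site, since the untilts have characteristic $0$.
It attaches to the pair $(\cN,\theta)$ a class in
the cohomology with supports $H^2_{e(P)}(Z,\bF_p)$.
We define $c$ to be the corresponding morphism.
It is $G$-invariant, because $(\cN,\theta)$ is $G$-equivariant.
The class $e^*c$ is the first Chern class of $e^*\cN$.
We have $e^*\cK \simeq \cO_P(1)$ and
$e^*\cL=\sE'/\cO^2 \simeq \cO_P(-1)$.
Hence $e^*\cN \simeq \cO_P(-2)$.
\end{proof}

\section{Retraction from a parabolic induction}\label{sec:retr}

In this section, we assume that $A$ is $\cJ$-null.
We fix $m \in \bZ$ and put $V=H^m(A)$.
Let $\ell_0 \in \bP^1(F)$ be the line spanned by the first standard
basis vector. Its stabilizer is $B$.
We put
\[
 I(V)=H^m(\partial,A)=C^{\infty}(\bP^1(F),V),
\]
where $G$ acts by $(gf)(\ell)=gf(g^{-1}\ell)$.
Sending $f$ to the function $g \mapsto gf(g^{-1}\ell_0)$,
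we identify $I(V)$ with $\Ind_B^G(V|_B)$.
We view $V$ as the subrepresentation of constant functions.

By Lemma \ref{lem:class}, we have a morphism
\[
 c \otimes \id \colon e_*A=e_*\bF_p \otimes \cA \lra \cA[2].
\]
It induces $G$-equivariant maps
\[
 \gamma \colon V \subset H^m(P,A) \lra H^{m+2}(Z,\cA), \qquad
 \gamma_{\partial} \colon I(V) \lra H^{m+2}(Z_{\partial},\cA).
\]
For $v \in V$, the class $\gamma_{\partial}(v)$ is the restriction of
$\gamma(v)$.

For an affinoid perfectoid space $S$ over $\Spd C$,
we define $\varepsilon_S$ as the composite
\begin{align*}
 H^{m+2}(Z_{\partial,S},\cA) \simeq H^{m+2}(Z_S,\cA)
 &\xrightarrow{e^*} H^{m+2}(P_S,A)\\
 &\lra H^0(S,R^{m+2}\pr_*A) \lra H^0(S,V).
\end{align*}
Here the first isomorphism is given by Lemma \ref{lem:support},
and the last map takes the coefficient of $h$ in Lemma \ref{lem:P1}.
Each of these maps is compatible with the pullback along
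a morphism $S' \to S$.
We write $\varepsilon$ for $\varepsilon_{\Spd C}$, and put
\[
 \Phi=\varepsilon \circ \gamma_{\partial} \colon I(V) \lra V .
\]

\begin{lem}\label{lem:Phi}
The map $\Phi$ is $G$-equivariant, and $\Phi(v)=-2v$ for $v \in V$.
\end{lem}
\begin{proof}
The first claim holds because $e$ is $G$-equivariant and
$c$ and $h$ are $G$-invariant.
The unique extension of $\gamma_{\partial}(v)$ to $Z$ is $\gamma(v)$.
We have $e^*\gamma(v)=-2h \otimes v$ by Lemma \ref{lem:class}.
This gives the second claim.
\end{proof}

\begin{prop}\label{prop:rigid}
The map $\Phi$ factors through the surjection
$I(V) \to \Ind_B^G(V_N)$.
\end{prop}
\begin{proof}
For a compact open subgroup $U$ of $\ol{N}$ and $v \in V$,
let $f_{U,v} \in I(V)$ be the function supported on $U\ell_0$ such that
$f_{U,v}(g\ell_0)=gv$ for $g \in U$.
The kernel of the surjection is $\Ind_B^G(V(N))$.
Cutting $\bP^1(F)$ into small balls, we see that it is spanned by
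the $G$-translates of the functions $f_{U,v}$ with $v \in V(N)$.
Hence it suffices to show
\begin{equation}\label{eq:rigid}
 \Phi(f_{U,n(u)v})=\Phi(f_{U,v})
\end{equation}
for all $U$, $v \in V$ and $u \in F$.

We put $Z_0=\rho^{-1}(\ell_0)$.
The restriction of $c \otimes \id$ to $Z_0$ gives a $B$-equivariant map
$\gamma_0 \colon V \to H^{m+2}(Z_0,\cA)$.
The action of $U$ identifies the open and closed subspace
$\rho^{-1}(U\ell_0)$ of $Z_{\partial}$ with $\underline{U} \times Z_0$,
and the restriction of $\cA$ with the pullback of $\cA|_{Z_0}$.
So pullback and extension by zero define a map
\[
 \iota_S \colon H^{m+2}(Z_{0,S},\cA) \lra H^{m+2}(Z_{\partial,S},\cA),
\]
which is functorial in $S$.
A cohomology class on $\underline{U} \times Z_0$ is determined by
its restrictions to the fibers over the points of $U$.
Therefore the $G$-invariance of $c$ implies
\begin{equation}\label{eq:iota}
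 \iota_{\Spd C}(\gamma_0(v))=\gamma_{\partial}(f_{U,v}).
\end{equation}

The bundle $\sE'$ at $\ell_0$ is $\cO(\infty) \oplus \cO$.
A section $\beta \in H^0(X_S,\cO(\infty))$ defines an automorphism
$n(\beta)$ of this bundle, hence an automorphism of $Z_{0,S}$ over $S$.
It carries $\sE''$ isomorphically onto $n(\beta)\sE''$.
So it lifts to the $G$-torsor and to $\cA$, and acts on
$H^{m+2}(Z_{0,S},\cA)$.
If $\beta$ belongs to $F \subset H^0(X_S,\cO)$,
this is the action of the element $n(\beta)$ of $B$.

The functor $S \mapsto H^0(X_S,\cO(\infty))$ is represented by
the perfectoid open unit disc over $C^{\flat}$
by \cite[Proposition II.2.2]{FS21}.
Let $S$ be a closed disc in it which contains the two $C^{\flat}$-points
$0$ and $u$, and let $\beta$ be the universal section over $S$.
Let $x \in H^{m+2}(Z_{0,S},\cA)$ be the image under $n(\beta)$ of the
pullback of $\gamma_0(v)$.
The restrictions of $x$ to the points $0$ and $u$ of $S$ are
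$\gamma_0(v)$ and $\gamma_0(n(u)v)$.
By \eqref{eq:iota} and the functoriality of $\varepsilon_S$,
the locally constant function
\[
 \varepsilon_S(\iota_S(x)) \colon \lvert S \rvert \lra V
\]
takes the value $\Phi(f_{U,v})$ at $0$ and
the value $\Phi(f_{U,n(u)v})$ at $u$.
Since $S$ is connected, we obtain \eqref{eq:rigid}.
\end{proof}

The next lemma is a special case of the full faithfulness of
parabolic induction in characteristic $p$ due to Vign\'eras \cite{Vig16}.
We include the short proof.

\begin{lem}\label{lem:summand}
Let $\tau$ be a representation of $T$.
Any direct summand of $\Ind_B^G \tau$ is of the form $\Ind_B^G \sigma$
for a direct summand $\sigma$ of $\tau$.
\end{lem}
\begin{proof}
The kernel of the evaluation $\Ind_B^G \tau \to \tau$ at $1$ is
$C_{\mathrm{c}}^{\infty}(N,\tau)$, where $N$ acts by translation.
The characteristic function of a compact open subgroup of $N$ is a sum of
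$p$ translates of the characteristic function of a subgroup of index $p$.
Hence $C_{\mathrm{c}}^{\infty}(N,\tau)_N=0$, and
$(\Ind_B^G \tau)_N=\tau$.
By Frobenius reciprocity, the map
$\End_T(\tau) \to \End_G(\Ind_B^G \tau)$ is bijective.
We apply this to idempotents.
\end{proof}

\begin{prop}\label{prop:induced}
Assume that $p$ is odd and $A$ is $\cJ$-null.
Then for each $m \in \bZ$ there is a representation $\sigma$ of $T$
such that $H^m(A) \simeq \Ind_B^G \sigma$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:Phi} and Proposition \ref{prop:rigid},
multiplication by $-2$ on $V$ factors through $\Ind_B^G(V_N)$.
Hence $V$ is a direct summand of $\Ind_B^G(V_N)$,
and we can apply Lemma \ref{lem:summand}.
\end{proof}

\section{Cohomology of parabolic inductions}\label{sec:ind}

In this section, $p$ is arbitrary.
We fix $C$ and a representation $\sigma$ of $T$.
We put $K=C^{\flat}$.
Let $\fm$ be the maximal ideal of $\cO_K$ and put $\kappa=\cO_K/\fm$.
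We let $F^{\times}$ act on $\sigma$ through
$a \mapsto \mathrm{diag}(a,a^{-1})$.
We write $F^{\times}=\varpi^{\bZ} \times \mu \times U_1$,
where $\mu=\mu_{q-1}(F)$ and $U_1=1+\varpi\cO_F$.

Let $Y$ be the moduli space of sections of $\sE$
which are nonzero at every geometric point of the base.
The bundle $\sE$ is the direct image of $\cO(1)$ from the curve for the
unramified quadratic extension of $F$.
We apply \cite[Proposition II.2.2]{FS21} to this extension and to
the Lubin--Tate series $\varpi s+s^{q^2}$.
It shows that $Y$ is the perfectoid punctured open unit disc over $K$,
with a coordinate $s$ such that $\varpi$ acts by $s \mapsto s^{q^2}$ and
$\zeta \in \mu=\bF_q^{\times}$ acts by $s \mapsto \zeta s$.
The quotient
\[
 \cC=Y/\varpi^{\bZ}
\]
is a quasi-compact quasi-separated perfectoid space.
We write $\cF_{\sigma}$ for the sheaf on $\cC$ defined by
the torsor $Y \to \cC$.
It has an action of $\cO_F^{\times}$.

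\begin{lem}\label{lem:HS}
There is a spectral sequence
\[
 H^i\bigl(U_1,H^j(\cC,\cF_{\sigma})^{\mu}\bigr) \Longrightarrow
 \cJ_C^{i+j}(\Ind_B^G \sigma),
\]
where the action of $U_1$ on $H^j(\cC,\cF_{\sigma})$ is smooth.
\end{lem}
\begin{proof}
The morphism $f \colon \cM/B \to \bP^1_C$ is pro-\'etale locally
the projection from the product with the profinite set $G/B$.
The $T$-torsor $\cM/N \to \cM/B$ defines a sheaf $\cF_{\sigma}$ on $\cM/B$.
By \eqref{eq:stalk}, the natural morphism
$\cF_{\Ind_B^G \sigma} \to Rf_*\cF_{\sigma}$ is an isomorphism.
Hence $\cJ_C(\Ind_B^G \sigma)=R\Gamma(\cM/B,\cF_{\sigma})$.

We fix a section $t$ of $\det \sE$ with divisor $\infty$.
A point of $\cM$ is a pair $(s_1,s_2)$ of sections of $\sE$ such that
$s_1 \wedge s_2=\lambda t$ for a section $\lambda$ of
$\underline{F^{\times}}$.
We claim that $(s_1,s_2) \mapsto (s_1,\lambda)$ induces
\[
 \cM/N \simeq Y \times \underline{F^{\times}} .
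\]
Indeed, a point $s_1$ of $Y$ defines a subbundle $\cO \subset \sE$
by the stability of $\sE$, and the quotient is $\det \sE$.
The inverse image of $\lambda t \colon \cO \to \det \sE$ is
an extension of $\cO$ by $\cO$.
The possible $s_2$ are its splittings, which form a pro-\'etale $F$-torsor
by \cite[Proposition II.2.5]{FS21}.

The element $\mathrm{diag}(a,d)$ sends $(s_1,\lambda)$ to $(as_1,ad\lambda)$.
So the locus $\lambda=1$ identifies $\cM/B$ with $Y/F^{\times}$,
and reduces the $T$-torsor to the $F^{\times}$-torsor $Y$.
Then $\cC \to \cM/B$ is an $\cO_F^{\times}$-torsor.
Taking the colimit of the Hochschild--Serre spectral sequences of
its finite quotients, we obtain the claim,
since the order of $\mu$ is prime to $p$.
\end{proof}

We put $R=\bF_p[\varpi^{\bZ}]$, which is a principal ideal domain.
We view $\sigma$ as an $R$-module.
Let $E$ be the $R$-module $K/\fm$, where $\varpi$ acts by
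$x \mapsto x^{q^2}$.

\begin{lem}\label{lem:AS}
After possibly replacing the action of $\varpi$ on $E$ by its inverse,
$\Tor_1^R(E,\sigma)$ is a direct summand of $H^1(\cC,\cF_{\sigma})^{\mu}$,
and $E \otimes_R \sigma$ is a direct summand of $H^2(\cC,\cF_{\sigma})^{\mu}$,
as $\bF_p$-vector spaces.
\end{lem}
\begin{proof}
Take $r \in \lvert K^{\times} \rvert$ with $r<1$.
For $j \in \bZ$, we put $r_j=r^{q^{-2j}}$ and
\[
 Y_j=\{ r_j \leq \lvert s \rvert \leq r_{j+1} \}, \qquad
 W_j=Y_{j-1} \cap Y_j=\{ \lvert s \rvert=r_j \}.
\]
These are affinoid perfectoid open subspaces of $Y$.
The $Y_j$ cover $Y$, only consecutive ones meet,
and $\varpi^{\bZ}$ permutes them simply transitively.
Hence $R\Gamma(\cC,\cF_{\sigma})$ is the fiber of the difference of
the two restriction maps
\[
 R\Gamma(Y_0,\bF_p) \otimes \sigma \lra R\Gamma(W_0,\bF_p) \otimes \sigma,
\]
where the restriction to $W_1$ is transported to $W_0$ by the diagonal action
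of a generator of $\varpi^{\bZ}$.
The cohomology of $\bF_p$ on an affinoid perfectoid space $W$ over $K$ is
computed by $\Fr-1 \colon \cO(W) \to \cO(W)$,
where $\Fr$ is the $p$-th power map.
So we put
\[
 \cR'=\Bigl[ \bigoplus_{j \in \bZ} \cO(Y_j) \lra
 \bigoplus_{j \in \bZ} \cO(W_j) \Bigr],
\]
placed in degrees $0$ and $1$ with the \v{C}ech differential,
and let $\cR$ be the mapping fiber of $\Fr-1$ on $\cR'$.
This is a bounded complex of free $R$-modules with an action of $\mu$.
The complex $R\Gamma(\cC,\cF_{\sigma})$ is computed by the coinvariants of
$\varpi^{\bZ}$ on $\cR \otimes_{\bF_p} \sigma$,
compatibly with the action of $\mu$.

A function on $Y_j$ or $W_j$ is a convergent series
$\sum_{i \in \bZ[1/p]} x_i s^i$ with $x_i \in K$.
The series involving only negative exponents form direct summands
$\cR'_-$ of $\cR'$ and $\cR_-$ of $\cR$,
compatibly with $\Fr$, $\varpi$ and $\mu$.
On both $Y_j$ and $W_j$, the space of such series is
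\[
 H_j=\Bigl\{ \sum_{i>0} x_i s^{-i} \Bigm|
 \lvert x_i \rvert r_j^{-i} \to 0 \Bigr\},
\]
where the limit is taken along the complements of finite sets of indices.
Hence $\cR'_-$ is the telescope of the inclusions $H_j \subset H_{j+1}$.
It is quasi-isomorphic to $H[-1]$, where $H=\bigcup_j H_j$.

Let $H^{\circ} \subset H$ be the subspace of series with
all coefficients in $\fm$.
An element $x$ of $H^{\circ}$ has norm less than $1$ on $W_j$ for large $j$.
Then $\sum_{k \geq 0} \Fr^k(x)$ converges in $H_j$.
It follows that $\Fr-1$ is bijective on $H^{\circ}$.
An element of $H$ has only finitely many coefficients outside $\fm$, so that
\[
 H/H^{\circ}=\bigoplus_{i \in \bZ[1/p],\ i>0} (K/\fm) s^{-i}.
\]
The map $\Fr$ carries the summand of index $i$ bijectively onto
that of index $pi$.
So $\Fr-1$ is injective on $H/H^{\circ}$, and we obtain a quasi-isomorphism
\[
 \cR_- \lra \bigoplus_{i \in \bZ_{>0},\ p \nmid i} (K/\fm) s^{-i} [-2].
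\]
In the target, the class of $xs^{-iq^2}$ equals that of $x^{q^{-2}}s^{-i}$.
Hence each summand is stable under $\varpi^{\bZ}$, and is isomorphic to $E$
up to inverting the action.
The group $\mu$ acts on the summand of index $i$ by the
$i$-th power of a fixed faithful character $\mu \to \bF_q^{\times}$.
We choose positive integers prime to $p$ which represent the classes
modulo $q-1$.
The sum of the corresponding summands is
$E \otimes_{\bF_p} \bF_p[\mu]$.
Therefore $R\Gamma(\cC,\cF_{\sigma})^{\mu}$ has the direct summand
$E \otimes_R^{\bL} \sigma[-2]$.
\end{proof}

The next lemma is insensitive to inverting the action of $\varpi$ on $E$.

\begin{lem}\label{lem:E}
\begin{enumerate}
\item\label{en:tor}
If $\sigma$ has a nonzero $R$-torsion element, then
$\Tor_1^R(E,\sigma) \neq 0$.
\item\label{en:free}
If $\sigma$ is nonzero and torsion-free over $R$, then
$E \otimes_R \sigma \neq 0$.
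If further $\kappa$ is uncountable, then
the cardinality of $E \otimes_R \sigma$ is at least that of $\kappa$.
\end{enumerate}
\end{lem}
\begin{proof}
Up to a unit, a nonzero element $a$ of $R$ is a polynomial in $\varpi$
with a nonzero constant term.
It acts on $K$ by a separable additive polynomial over $\bF_p$ of
degree $q^{2\deg a}$.
If $a$ is irreducible, this polynomial has a nonzero root in
$\ol{\bF}_p \subset E$.
So $\Tor_1^R(E,R/aR) \neq 0$.
The functor $\Tor_1^R(E,-)$ is left exact,
since $R$ is a principal ideal domain.
This shows the claim \ref{en:tor}.

The module $E$ is divisible, since $K$ is algebraically closed.
If $x \in K$ satisfies $\lvert x \rvert>1$, then
$\lvert a(x) \rvert>1$ for every nonzero $a \in R$.
Hence the torsion submodule of $E$ is contained in $\kappa$,
and is equal to $\ol{\bF}_p$.
So $E/\ol{\bF}_p$ is a nonzero vector space over the fraction field $Q$ of $R$,
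and it contains $\kappa/\ol{\bF}_p$.
The claim \ref{en:free} follows from the surjection
$E \otimes_R \sigma \to (E/\ol{\bF}_p) \otimes_Q (Q \otimes_R \sigma)$.
\end{proof}

\begin{prop}\label{prop:ind}
Assume that $\sigma \neq 0$, and put $V=\Ind_B^G \sigma$.
Assume that $\cJ^0_C(V)=\cJ^1_C(V)=0$.
Then $\sigma$ is torsion-free over $R$, and $\cJ^2_C(V) \neq 0$.
If $\kappa$ is uncountable, the cardinality of $\cJ^2_C(V)$ is
at least that of $\kappa$.
\end{prop}
\begin{proof}
Since $U_1$ is a pro-$p$ group, a nonzero representation $M$ of $U_1$
has a nonzero invariant vector.
A linear retraction $M \to M^{U_1}$ gives an equivariant map
$M \to C^{\infty}(U_1,M^{U_1})$.
It is injective on the invariants, hence injective.
Therefore $M$ and $M^{U_1}$ have the same cardinality if $M$ is uncountable.

We put $M^j=H^j(\cC,\cF_{\sigma})^{\mu}$.
By Lemma \ref{lem:HS}, we have $(M^0)^{U_1}=\cJ^0_C(V)=0$, so that $M^0=0$.
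Then we have $(M^1)^{U_1}=\cJ^1_C(V)=0$, so that $M^1=0$.
Hence $\cJ^2_C(V)=(M^2)^{U_1}$.
Now the claims follow from Lemma \ref{lem:AS} and Lemma \ref{lem:E}.
\end{proof}

The following corollary contains the conjecture in \cite[\S 1.4]{HM22}.

\begin{cor}\label{cor:HM}
Assume that $\sigma$ is nonzero and finite-dimensional, and that
$\Ind_B^G \sigma$ has no nonzero $\mathrm{SL}_2(F)$-invariant vector.
Then $\cJ^1_C(\Ind_B^G \sigma) \neq 0$.
\end{cor}
\begin{proof}
Since $Y$ is connected, Lemma \ref{lem:HS} gives
$\cJ^0_C(\Ind_B^G \sigma)=\sigma^{F^{\times}}$.
This space equals $(\Ind_B^G \sigma)^{\mathrm{SL}_2(F)}$, which is zero.
Since $\sigma$ is a torsion $R$-module,
the claim follows from Proposition \ref{prop:ind}.
\end{proof}

\section{Conservativity}\label{sec:cons}

In this section, we assume that $p$ is odd.

\begin{thm}\label{thm:main}
Let $A$ be a nonzero object of $D^+(G)$.
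Then there is $C_0$ such that $\cJ_C(A) \neq 0$ for every $C \supset C_0$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:basic} (\ref{en:inj}),
it suffices to show that $A$ is not $\cJ$-null.
Suppose that $A$ is $\cJ$-null.
Let $m$ be the least integer such that $V=H^m(A)$ is nonzero,
and put $V'=H^{m+1}(A)$.
By Proposition \ref{prop:induced}, we have
$V \simeq \Ind_B^G \sigma$ for a nonzero $\sigma$.

We take $C$ whose residue field $\kappa$ is uncountable and has
cardinality greater than that of $V'$.
The spectral sequence
\[
 \cJ^i_C(H^j(A)) \Longrightarrow \cJ^{i+j}_C(A)=0
\]
shows that $\cJ^0_C(V)=\cJ^1_C(V)=0$, and that the differential
$\cJ^0_C(V') \to \cJ^2_C(V)$ is surjective.
By Lemma \ref{lem:basic} (\ref{en:H0}), the cardinality of $\cJ^2_C(V)$ is
at most that of $V'$.
This contradicts Proposition \ref{prop:ind}.
\end{proof}

\begin{cor}\label{cor:iso}
A morphism $f$ in $D^+(G)$ is an isomorphism if and only if
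$\cJ_C(f)$ is an isomorphism for every $C$.
\end{cor}
\begin{proof}
We apply Theorem \ref{thm:main} to the cone of $f$.
\end{proof}

\begin{cor}\label{cor:family}
Let $\Lambda$ be a commutative $\bF_p$-algebra, and let $\pi$ be a
smooth representation of $G$ on a flat $\Lambda$-module.
Let $k$ be the residue field of a prime ideal of $\Lambda$.
Then $\pi \otimes_{\Lambda} k \neq 0$ if and only if
$\cJ_C(\pi) \otimes^{\bL}_{\Lambda} k \neq 0$ for some $C$.
\end{cor}
\begin{proof}
The functor $\cJ_C$ commutes with direct sums, and has finite
cohomological dimension by \cite[Corollary 2.8.3]{Hub96}.
Using a free resolution of $k$, we obtain
$\cJ_C(\pi) \otimes^{\bL}_{\Lambda} k \simeq \cJ_C(\pi \otimes_{\Lambda} k)$.
We apply Theorem \ref{thm:main} to $\pi \otimes_{\Lambda} k$,
viewed as a representation over $\bF_p$.
\end{proof}

Finally, we give two statements for a fixed field $C$.
Let $\cJ_{\square,C}$ be the functor on solid almost $\cO^+/p$-modules
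with Frobenius defined in \cite[\S 1.2]{HM22}.
It is a pullback followed by a direct image along a proper morphism
in the six functor formalism of \cite{Man22}.
In particular, it commutes with extension of $C$.
Further, we have
\begin{equation}\label{eq:RH}
 \cJ_C(A) \simeq \cJ_{\square,C}(A \otimes \cO^{+a}/p)^{\varphi}
\end{equation}
for every $A \in D^+(G)$ by \cite[\S 1.2]{HM22},
where $(-)^{\varphi}$ is the right adjoint of $- \otimes \cO^{+a}/p$.

\begin{cor}\label{cor:fixed}
Let $C$ be arbitrary.
\begin{enumerate}
\item
For a nonzero $A \in D^+(G)$, we have
$\cJ_{\square,C}(A \otimes \cO^{+a}/p) \neq 0$.
\item
For a nonzero admissible representation $\pi$ of $G$ over
a finite field of characteristic $p$, we have $\cJ_C(\pi) \neq 0$.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem \ref{thm:main}, there is an extension $C'$ of $C$ such that
$\cJ_{C'}(A) \neq 0$.
Then $\cJ_{\square,C'}(A \otimes \cO^{+a}/p) \neq 0$ by \eqref{eq:RH}.
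This object is the pullback of $\cJ_{\square,C}(A \otimes \cO^{+a}/p)$,
which gives the first claim.
For an admissible $\pi$, the groups $\cJ^i_C(\pi)$ are independent of $C$
by \cite[Theorem 1.1]{Sch18}.
So the second claim also follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
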